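\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Med}{Med}
\DeclareMathOperator{\Cov}{Cov}

\title{Universality of restricted singular values of matrices with
independent columns and the neighborliness of random polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an $n\times N$ matrix with independent isotropic log-concave
columns, $N\le\exp(n^c)$, and let $G$ be a standard Gaussian matrix of
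the same size. We prove that for every subset $T$ of the Euclidean unit
ball, with overwhelming probability, $\inf_{z\in T}|Az|$ differs from
$\E\inf_{z\in T}|Gz|$ by at most $n^{1/2-c}$. No convexity or other
property of $T$ is assumed. The same holds for independent
sub-exponential entries. We deduce that the symmetric convex hull of
$N\ge(1+\eps)n$ random points of any centered convex body has the same
neighborliness as the Gaussian polytope, up to a factor $1+O(n^{-c})$.
Thus the threshold for the reconstruction of \emph{all} sparse vectors
by $\ell_1$ minimization is universal, in particular when $N$ is
proportional to $n$.
\end{abstract}

\section{Introduction}

Let $A$ be a matrix with columns $X_1,\dots,X_N\in\R^n$, $N\ge n$, and
let $K(A)$ be the convex hull of the points $\pm X_i$. The
\emph{neighborliness} $\nu(A)$ is the largest $m$ such that $K(A)$ has
$2N$ vertices and any $m$ of them, no two opposite, span a face. (We set
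$\nu(A)=0$ if there are fewer vertices.) By a theorem of Donoho
\cite{D1}, it is also the largest $m$ such that every $m$-sparse
$z\in\R^N$ is the only solution of
$$
(P)\qquad \min\|x\|_1,\quad Ax=Az .
$$

Adamczak, Litvak, Pajor and Tomczak-Jaegermann \cite{ALPT} proved that
$\nu(A)\ge cn/\log^2(CN/n)$ with high probability when the $X_i$ are
independent, isotropic and log-concave. Their proof goes through the
Restricted Isometry Property (RIP), and they showed that the RIP may
fail beyond this level. Much more is known for the matrix $G$ with
independent $N(0,1)$ entries. Its neighborliness has the largest
possible order, $n/\log(eN/n)$ (see \cite{LN}), and precise lower bounds
were computed in \cite{D2,DT1}. Donoho and Tanner \cite{DT2} observed
numerically that many other ensembles reconstruct a typical sparse
vector as well as $G$ does, and asked how far this universality extends.

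We show that the neighborliness itself is universal for the ensemble of
\cite{ALPT}. By Theorem \ref{thm:neighborly}, for
$(1+\eps)n\le N\le\exp(n^c)$ and with overwhelming probability,
\begin{equation}\label{intro:nu}
\nu(A)=\bigl(1+O_\eps(n^{-c})\bigr)\Med\nu(G).
\end{equation}
Since $\nu$ is a linear invariant, this applies to points drawn from any
convex body with barycenter at the origin. We do not compute the
Gaussian value; any upper or lower bound for it now holds for every
convex body.

Both $\nu(A)$ and the lower isometry constant are governed by the
\emph{restricted smallest singular values}
$$
s_T(A)=\inf_{z\in T}|Az|,\qquad T\subset\R^N,
$$
for suitable nonconvex sets $T$. Our main result, Theorem
\ref{thm:main}, treats all sets. For $N\le\exp(n^c)$ and every nonempty
$T\subset B_2^N$, with overwhelming probability,
\begin{equation}\label{intro:s}
\bigl|s_T(A)-\E s_T(G)\bigr|\le n^{1/2-c}.
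\end{equation}
This holds when
\begin{itemize}
\item the columns of $A$ are independent, isotropic and log-concave;
\item the entries of $A$ are independent, centered, of variance one and
uniformly sub-exponential.
\end{itemize}
The corresponding statement for $\sup_{z\in T}|Az|$ is false, so the
isometry constant is not universal.

Let us compare (\ref{intro:s}) with earlier work. For independent
entries, Bayati, Lelarge and Montanari \cite{BLM} proved the
universality of the threshold for \emph{most} faces of $K(A)$. Oymak and
Tropp \cite{OT}, whose work is the closest to ours, showed for
independent entries and $N=O(n)$ that Gordon's lower bound \cite{Gor}
for $s_T$ persists, and that it is attained when $T$ is convex. For
nonconvex sets that bound need not be attained, even by $G$. Han and
Shen \cite{HS} compared minima over general sets of vectors with small
coordinates, again for independent entries and proportional dimensions.
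Montanari and Saeed \cite{MS} allow dependent coordinates, but optimize
over directions in which the marginals are assumed to be nearly
Gaussian. Bounds up to multiplicative constants are known for
independent rows \cite{LM,DLR} and for independent sub-gaussian columns
\cite{PV}. To our knowledge, (\ref{intro:s}) is new in this generality
even for random signs.

The proof writes the columns as stochastic integrals by means of Eldan's
stochastic localization \cite{E}. This representation was used for
Gaussian comparison in \cite{EL,EMZ}. The difficulty is that a
log-concave vector has non-Gaussian marginals, and the optimal vector
$Az$ might point in a direction where this happens. We deal with it in
three steps.
\begin{itemize}
\item We find a large \emph{convex} set $U$ of directions in which all
the columns are nearly Gaussian.
\item We replace the Euclidean norm by $(1-\lambda)h_U+\lambda|\cdot|$,
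where $h_U$ is the support function of $U$, and compare $A$ with $G$.
The leading error is quadratic in $\lambda$ and does not involve the
cardinality of $T$. The computation builds on Gaussian integration by
parts for Gibbs measures, as in Chatterjee's proof of the
Sudakov--Fernique inequality \cite{Ch}.
\item An infimum over $T$ is concave in $\lambda$. This carries the
comparison from small $\lambda$ to $\lambda=1$.
\end{itemize}

Section \ref{sec:prelim} collects the results that we quote. In Section
\ref{sec:rsv} we state the main theorem and reduce it to a statement
about stochastic integrals. Section \ref{sec:faces} contains the
applications to kernels and polytopes. Section \ref{sec:tech} contains
the proof of the technical result and examples showing its limits.

\section{Notation and preliminaries}\label{sec:prelim}

We write $|\cdot|$ for the Euclidean norm and for cardinality, $B_2^n$
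for the Euclidean ball, $\|\cdot\|$ and $\|\cdot\|_\HS$ for the operator
and Hilbert--Schmidt norms, and $\|\xi\|_{L_p}=(\E|\xi|^p)^{1/p}$. The
letters $g,\tilde g$ denote independent standard Gaussian vectors. For a
bounded set $T$ let $h_T(x)=\sup_{z\in T}\la x,z\ra$ and
$w(T)=\E h_T(g)$. A random vector is isotropic if it is centered and has
identity covariance. The letters $C,c,\dots$ denote positive constants,
universal unless stated otherwise. In all proofs $n$ is sufficiently
large; small $n$ is absorbed by the constants in the probability bounds.

We use freely Gaussian concentration, Gaussian integration by parts, the
Burkholder--Davis--Gundy inequality with constant $C\sqrt p$, and
Sudakov's inequality: a set $V$ has an $r$-net of cardinality at most
$\exp(Cw(V)^2/r^2)$.

A random vector or matrix $M$ is called \emph{$a$-sub-gaussian} if
$\E\exp\Tr(B^*M)\le\exp(a^2\|B\|_\HS^2/2)$ for all $B$. A stochastic
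integral whose quadratic variation matrix is at most $a^2I$ has this
property, and so does a matrix with independent $a$-sub-gaussian
columns. The following is the sub-gaussian form of Chevet's inequality,
a consequence of Talagrand's majorizing measure theorem (see
\cite{V}, Sections 8.6 and 8.7).

\begin{lemma}\label{lem:chevet}
Let $M$ be an $a$-sub-gaussian $n\times N$ matrix, $V\subset2B_2^n$,
$T\subset B_2^N$ and $t\ge1$. With probability at least $1-2e^{-t^2}$,
$$
\sup_{v\in V,\,z\in T}|\la v,Mz\ra|\le Ca\,\bigl(w(V)+w(T)+t\bigr).
$$
\end{lemma}

We need two results from \cite{ALPT}. The first is a case of Theorem 3.3
there, and the second follows from Theorem 5.1 and Lemma 2.7 there.

\begin{lemma}\label{lem:alpt}
\emph{i)} Let $1\le m\le n\le N$, $a\ge1$ and $\theta\in(0,1)$. Let $Y$
have independent $a$-sub-gaussian columns $Y_i$. With probability at
least $1-Ce^{-c\sqrt m}-2\PP(\max_i\bigl||Y_i|^2/n-1\bigr|\ge\theta)$,
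all $m$-sparse unit vectors $z$ satisfy
$$
\bigl||Yz|^2/n-1\bigr|\le Ca^2\sqrt{m\log(eN)/n}+\theta .
$$
\emph{ii)} If $A$ has at most $2n$ independent isotropic log-concave
columns, then $\|A\|\le C\sqrt n$ with probability at least
$1-Ce^{-c\sqrt n}$.
\end{lemma}

Finally we recall stochastic localization; see \cite{KL} for an
exposition. Let $X$ be a centered random vector which is bounded or has
a log-concave density. Let $\theta_t=tX+B_t$, where $B$ is an
independent Brownian motion. Given $(\theta_s)_{s\le t}$, the law of $X$
has density proportional to $\exp(\la\theta_t,x\ra-t|x|^2/2)$ with
respect to its original law. Denote its mean by $a_t$ and its covariance
by $\Sigma_t=\Sigma(t,\theta_t)$. Then $a_0=0$, $a_\infty=X$, and for a
Brownian motion $W$,
\begin{equation}\label{eq:sl}
da_t=\Sigma_t\,dW_t,\qquad
d\Sigma_t=\sum_l\partial_{\theta_l}\Sigma(t,\theta_t)\,dW_{t,l}
-\Sigma_t^2\,dt .
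\end{equation}
The entries of $\partial_{\theta_l}\Sigma$ are third central moments of
the conditional law.

\begin{lemma}\label{lem:kl}
Let $X\in\R^n$, $n\ge2$, be isotropic and log-concave.

\emph{i)} \emph{(\cite{K})} The Poincar\'e constant of $X$ is at most
$C\log n$.

\emph{ii)} \emph{(\cite{KL})} For $0<t\le c/\log^2n$ one has
$\PP(\sup_{s\le t}\|\Sigma_s\|\ge2)\le e^{-c/t}$.
\end{lemma}

The logarithm in i) has recently been removed (see \cite{BKL}), but we
shall not need this.

\section{Restricted singular values}\label{sec:rsv}

\subsection{Comparison with the Gaussian matrix}

\begin{thm}\label{thm:main}
There is a universal constant $c>0$ with the following property. Let
$n\le N\le\exp(n^c)$ and let $A$ be an $n\times N$ random matrix such
that either
\begin{itemize}
\item[a)] its columns are independent, isotropic and log-concave, or
\item[b)] its entries are independent and centered, have variance one,
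and satisfy $\E\exp(|a_{ij}|/\psi)\le2$.
\end{itemize}
Then for every nonempty $T\subset B_2^N$,
$$
\PP\Bigl(\bigl|s_T(A)-\E s_T(G)\bigr|>n^{1/2-c}\Bigr)\le C\exp(-n^c).
$$
The constant $C$ is universal in case a) and depends only on $\psi$ in
case b).
\end{thm}

\noindent{\bf Remark:} {\bf 1)} For $T\subset S^{N-1}$, Gordon's theorem
\cite{Gor} gives $\E s_T(G)\ge\sqrt{n-1}-w(T)$. Hence, with the same
probability,
\begin{equation}\label{eq:gordon}
s_T(A)\ge\sqrt n-w(T)-2n^{1/2-c}.
\end{equation}
{\bf 2)} The theorem extends, with an error $Cn^{1/2-c}$, to
$\inf_{z\in T}(|Az|+\phi(z))$ for any function $\phi$ bounded from
below. Normalize $\inf\phi=0$ and apply it to the sets $\{\phi\le r\}$,
$r=1,\dots,n$.

\medskip
We fix for the rest of the paper the parameters
\begin{equation}\label{eq:param}
\kappa=n^{1/240},\qquad \sigma=\kappa^{-6}=n^{-1/40},\qquad
L=\kappa^{1/4}.
\end{equation}
No attempt is made to optimize the exponents.

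\begin{definition}
An isotropic random vector in $\R^n$ is \emph{regular} if it equals
$\int_0^1\Gamma(t)\,dW_t$, where $W$ is a Brownian motion in some
filtration and $\Gamma$ is a continuous adapted matrix process with the
following properties. Set $Q(t)=\Gamma(t)\Gamma(t)^*$ and
$D(t)=Q(t)-\E Q(t)$. For all $s,t\in[0,1]$, $p\ge2$ and all symmetric
matrices $B$,
\begin{align}
&\|Q(t)\|\le\kappa\quad\text{almost surely},\tag{R1}\\
&\|\Tr(BD(t))\|_{L_p}\le\kappa p\,\|B\|_\HS,\tag{R2}\\
&\bigl\|\,\|Q(t)-Q(s)\|\,\bigr\|_{L_p}\le np\,|t-s|^{1/2}.\tag{R3}
\end{align}
\end{definition}

A regular vector is $\sqrt\kappa$-sub-gaussian and satisfies
$\|D(t)\|\le\kappa$. The standard Gaussian vector is regular.

\begin{thm}\label{thm:regular}
Let $n\le N\le e^\kappa$ and let $Y$ be an $n\times N$ matrix with
independent regular columns. For every finite nonempty $T\subset B_2^N$
with $w(T)\le\kappa\sqrt n$,
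$$
\PP\bigl(|s_T(Y)-\E s_T(G)|>C\sqrt n/\kappa\bigr)\le Ce^{-\kappa}.
$$
\end{thm}

This theorem is proved in Section \ref{sec:tech}. The restriction on the
width is removed by the next lemma, a weak converse to Gordon's theorem
which requires no convexity.

\begin{lemma}\label{lem:wide}
Let $T\subset B_2^N$ be finite, with $w(T)=\sqrt n/\eps^2$ for some
$\eps\le1$. Then $\E s_T(G)\le C(\eps\sqrt n+1)$.
\end{lemma}

\begin{proof}
Let $w=w(T)$. For $z\in T$ set $\hat z=(z,\eps)\in\R^{N+1}$ and
$y=y(z)=\hat G\hat z$, where $\hat G$ is $G$ with one more Gaussian
column. Let $s=\min_T|y|$, so that $\E s_T(G)\le\E s+\eps\sqrt n$. Put
$\alpha=10n/w$ and fix $\beta\ge(\log|T|)/n$. Denote by $[\,\cdot\,]$
the average over two independent points $z,z'\in T$, each drawn with
weight proportional to
$\exp(-\beta(|y|^2/2-\alpha\la\tilde g,z\ra))$. Integration by parts in
$\hat G$ gives
$$
0\le\E[|y|^2]=n\,\E[|\hat z|^2]-\frac\beta2\,
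\E\bigl[\|y\otimes\hat z-y'\otimes\hat z'\|_\HS^2\bigr].
$$
The last norm dominates both $\eps|y-y'|$ and $|y|\,|z-z'|-|y-y'|$, so
it is at least $\eps s|z-z'|/2$. Therefore
$$
\E(s^2Z)\le 8n/\eps^2,\quad\text{where}\quad
Z=\frac\beta2\,\E_{\tilde g}[|z-z'|^2]
=\frac1\alpha\,\E_{\tilde g}[\la\tilde g,z\ra].
$$
The last equality is integration by parts in $\tilde g$.

Let $z_*$ maximize $\la\tilde g,\cdot\ra$ on $T$. It is independent of
$\hat G$, so $\E_{\tilde g}|y(z_*)|^2\le8n$ with probability at least
$3/4$. The mean energy of a Gibbs measure exceeds the minimal energy by
at most $\beta^{-1}\log|T|\le n$. On this event we thus have
$\alpha\E_{\tilde g}[\la\tilde g,z\ra]\ge\alpha w-5n=\alpha w/2$, that
is, $Z\ge w^2/(20n)$. It follows that
$\Med s\le Cn/(\eps w)=C\eps\sqrt n$. Gaussian concentration completes
the proof.
\end{proof}

The link between the ensembles of Theorem \ref{thm:main} and regular
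vectors is the following condition. It is verified in the next
subsection for $N\le\exp(L^{1/4})$.

\begin{itemize}
\item {\bf Condition $H$:} The matrix $A$ can be coupled with a matrix
$Y$ with independent regular columns and a $(C/\sqrt L)$-sub-gaussian
matrix $\Delta$ so that
$$
\PP\bigl(\|A-Y-\Delta\|>1\bigr)\le\exp(-L^{1/4}).
$$
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By approximation we may assume that $T$ is finite. Suppose first that
$w(T)\le L^{1/4}\sqrt n$. Lemma \ref{lem:chevet} with $t=\sqrt n$ gives
$\max_T|\Delta z|\le CL^{-1/4}\sqrt n$. By Condition $H$ and Theorem
\ref{thm:regular},
$$
|s_T(A)-\E s_T(G)|\le CL^{-1/4}\sqrt n
$$
with probability at least $1-C\exp(-L^{1/4})$.

Now let $w(T)>L^{1/4}\sqrt n$. Adding a point to a nonempty subset of
$T$ increases its width by at most $1$. So there is $T'\subset T$ with
$L^{1/4}\sqrt n-1\le w(T')\le L^{1/4}\sqrt n$. We have
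$0\le s_T\le s_{T'}$. By Lemma \ref{lem:wide} and the first case, both
$\E s_T(G)$ and $s_T(A)$ are at most $CL^{-1/8}\sqrt n$, with the same
probability. This proves the theorem with $c=10^{-4}$.
\end{proof}

\subsection{Examples}

\subsubsection{The Log-Concave Ensemble}

\begin{lemma}
If the columns of $A$ are independent, isotropic and log-concave, and
$N\le\exp(L^{1/4})$, then Condition $H$ holds.
\end{lemma}

\begin{proof}
We localize each column $X$ independently. The conditional law at time
$t$ is $t$-strongly log-concave. Hence its Poincar\'e constant is at
most $1/t$, and $\|\Sigma_t\|\le1/t$. Let $\bar X$ have this law,
recentered. For a unit vector $v$ and a symmetric $B$,
$$
|\partial_v\Tr(B\Sigma)|
=\bigl|\E\la\bar X,v\ra\la B\bar X,\bar X\ra\bigr|
\le t^{-1/2}\bigl(4t^{-1}\E|B\bar X|^2\bigr)^{1/2}
\le2t^{-3/2}\|B\|_\HS .
$$
Thus
\begin{equation}\label{eq:third}
\|\partial_v\Sigma(t,\theta)\|_\HS\le2t^{-3/2}.
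\end{equation}

Let $\zeta$ be the first time at which $\|\Sigma_t\|=2$. By Lemma
\ref{lem:kl}, $\PP(\zeta\le1/L)\le e^{-cL}$. For unit $v$ we get
$$
\E\la a_{1/L},v\ra^2\le4/L+(\E\la X,v\ra^4)^{1/2}e^{-cL/2}\le C/L .
$$
So $R=\Cov(a_L-a_{1/L})=I-\Cov(a_{1/L})-\E\Sigma_L$ satisfies
$\|R-I\|\le C/L$. We take for the corresponding columns of $Y$ and
$\Delta$ the vectors
$$
R^{-1/2}(a_L-a_{1/L})\quad\text{and}\quad
a_{\zeta\wedge(1/L)}+(I-R^{-1/2})(a_L-a_{1/L})+(X-a_L).
$$
Their sum is $X$ unless $\zeta<1/L$. Hence $A=Y+\Delta$ with probability
at least $1-Ne^{-cL}$. By (\ref{eq:sl}), the second vector is a
stochastic integral with quadratic variation at most
$(4/L+CL^{-2}\cdot L+1/L)I$, as required.

It remains to check that the first vector, which is isotropic, is
regular. After a linear change of time from $[1/L,L]$ to $[0,1]$, its
process is $Q=(L-1/L)R^{-1/2}\Sigma_t^2R^{-1/2}$. Thus
$\|Q\|\le2L^3\le\kappa$, which is (R1). By (\ref{eq:third}), the
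function $\theta\mapsto\Tr(B\Sigma(t,\theta)^2)$ is
$4t^{-5/2}\|B\|_\HS$-Lipschitz. The Poincar\'e constant of $\theta_t$ is
at most $Ct^2\log n+t$. The usual moment bound under a Poincar\'e
inequality gives, for $t\ge1/L$,
$$
\bigl\|\Tr B(\Sigma_t^2-\E\Sigma_t^2)\bigr\|_{L_p}
\le Cp\,t^{-5/2}(t^2\log n+t)^{1/2}\|B\|_\HS\le CpL^2\|B\|_\HS .
$$
This implies (R2). Finally, (\ref{eq:sl}) and (\ref{eq:third}) give, for
$s,t\ge1/L$,
\begin{equation}\label{eq:holder}
\bigl\|\,\|\Sigma_t-\Sigma_s\|_\HS\bigr\|_{L_p}
\le C\bigl(pnL^3|t-s|\bigr)^{1/2}+\sqrt n\,L^2|t-s| .
\end{equation}
After the change of time, the left side of (R3) is therefore at most
$CL^5\sqrt{pn}\,|t-s|^{1/2}$, which is enough.
\end{proof}

\subsubsection{Matrices with independent sub-exponential entries}

\begin{lemma}
In case b) of Theorem \ref{thm:main}, Condition $H$ holds if
$N\le\exp(L^{1/4})$ and $n\ge n_0(\psi)$.
\end{lemma}

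\begin{proof}
Truncate the entries at the level $\sqrt L/4$, then center and normalize
them. With probability at least $1-2nN\exp(-\sqrt L/(4\psi))$, each
entry changes by at most $\exp(-c\sqrt L/\psi)$, and the matrix changes
by at most $1$ in norm. So we may assume that each entry $X$ satisfies
$|X|\le\sqrt L$.

Localize the entries independently. The variable $\xi=X-\theta_L/L$ has
law $N(0,1/L)$, and $X-a_L=\xi-\E(\xi\,|\,\theta_L)$. Hence $X-a_L$ is
$(2/\sqrt L)$-sub-gaussian, and $r^2=\E a_L^2\in[1-1/L,1]$. Let $Y$ have
the entries $a_L/r$, and let $\Delta=A-Y$. Since
$|a_L-a_L/r|\le C/\sqrt L$, the matrix $\Delta$ is
$(C/\sqrt L)$-sub-gaussian.

Rescale the time from $[0,L]$ to $[0,1]$. The conditional variances are
at most $L$. So for each column of $Y$ the matrix $Q$ is diagonal, with
independent entries in $[0,2L^3]$. This gives (R1), and (R2) follows
from Hoeffding's inequality. The conditional third central moments are
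at most $2L^{3/2}$ in absolute value, so (\ref{eq:holder}) and (R3) hold
as before.
\end{proof}

\section{The geometry of kernels and of random polytopes}\label{sec:faces}

In this section $\eps\in(0,1]$, $N\ge(1+\eps)n$, and $A$ has independent
isotropic log-concave columns. Note that $G$ is such a matrix. Theorem
\ref{thm:main} detects vectors that are almost in the kernel, and the
following standard lemma corrects them.

\begin{lemma}\label{lem:onto}
With probability at least $1-Ce^{-c\sqrt n}$, every $y\in\R^n$ can be
written as $y=Ax$ with $|x|\le C_\eps|y|/\sqrt n$ and
$\|x\|_1\le C_\eps|y|$.
\end{lemma}

\begin{proof}
Let $A_0$ consist of the first $N_0=\lceil(1+\eps)n\rceil\le2n$ columns.
For a unit vector $v$, the coordinates of $A_0^*v$ are independent and
have densities bounded by $1$. Hence
$\PP(|A_0^*v|\le2t\sqrt n)\le(Ct)^{N_0}$. Take a union bound over a
$ct$-net of $S^{n-1}$ of cardinality $(C/t)^n$, and use Lemma
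\ref{lem:alpt} ii). For a small $t=t(\eps)$ this shows that the smallest
singular value of $A_0^*$ is at least $t\sqrt n$. Now take
$x=A_0^*(A_0A_0^*)^{-1}y$, which is $2n$-sparse.
\end{proof}

\subsection{The position of the kernel}

The kernel of $G$ is uniformly distributed on the Grassmann manifold.
The kernel of $A$ lies at essentially the same distance from any given
set.

\begin{thm}\label{thm:kernel}
Let $(1+\eps)n\le N\le\exp(n^c)$ and let $T\subset B_2^N$ be nonempty.
With probability at least $1-C\exp(-n^c)$,
$$
\bigl|\dist(T,\ker A)-\Med\dist(T,\ker G)\bigr|\le C_\eps n^{-c}.
$$
\end{thm}

\begin{proof}
Theorem \ref{thm:main} applies to subsets of $2B_2^N$ with the error
$\delta\sqrt n$, where $\delta=2n^{-c}$. Put $T_\rho=T+\rho B_2^N$, and
let $\rho\in[0,1]$ be minimal with $\E s_{T_\rho}(G)\le\delta\sqrt n$.
With the required probability we have
$s_{T_\rho}(A)\le2\delta\sqrt n$ and, if $\rho\ge\delta$, also
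$s_{T_{\rho-\delta}}(A)>0$. By Lemma \ref{lem:onto},
$$
\rho-\delta\le\dist(T,\ker A)\le\rho+2C_\eps\delta .
$$
The same bounds hold for $G$, and hence for the median.
\end{proof}

\subsection{Neighborly polytopes}

\begin{thm}\label{thm:neighborly}
There is a universal constant $c'>0$ such that for
$(1+\eps)n\le N\le\exp(n^{c'})$ one has
$$
\bigl|\nu(A)-\Med\nu(G)\bigr|\le n^{-c'}\Med\nu(G)
$$
with probability at least $1-C_\eps\exp(-n^{c'})$.
\end{thm}

\begin{proof}
Let $c$ be the constant of Theorem \ref{thm:main}, $c'=c/4$ and
$\delta=n^{-c}$. Write $x_J$ for the restriction of $x$ to $J$, and let
$\mathcal C_m$ be the cone of vectors such that
$\|x_{J^c}\|_1\le\|x_J\|_1$ for some $J$ with $|J|\le m$. By the null
space characterization of $(P)$, we have $\nu(A)<m$ if and only if
$\ker A$ contains a nonzero vector of $\mathcal C_m$.

Let $\Lambda=C'_\eps\sqrt{\log N}$ with $C'_\eps$ large. The set of unit
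vectors with $\|x\|_1\le\sqrt n/\Lambda$ has width at most $\sqrt n/2$.
By (\ref{eq:gordon}) and Lemma \ref{lem:onto}, we may assume that
\begin{equation}\label{eq:kashin}
\|x\|_1\ge\sqrt n\,|x|/\Lambda\ \text{ for } x\in\ker A,
\qquad B_2^n\subset\Lambda K(A).
\end{equation}
Since $\|x\|_1\le2\sqrt m|x|$ on $\mathcal C_m$, this gives
$\nu(A)+1\ge n/(4\Lambda^2)$. Define
$$
T_m=\{z\in\mathcal C_m\cap B_2^N:\ \|z\|_1\ge\sqrt n/\Lambda\}.
$$
By (\ref{eq:kashin}), $\nu(A)<m$ implies $s_{T_m}(A)=0$. From now on let
$m$ be the least integer with $\E s_{T_m}(G)\le\delta\sqrt n$, where
$s_\emptyset=\infty$. It exists because $\nu(G)\le n$. By Theorem
\ref{thm:main} we may also assume that
$$
s_{T_{m-1}}(A)>0\quad\text{and}\quad s_{T_m}(A)\le2\delta\sqrt n .
$$
The first inequality shows that $\nu(A)\ge m-1$.

By the second, there is $z\in T_m$ with $|Az|\le2\delta\sqrt n$. Let $J$
be the corresponding set of coordinates. By (\ref{eq:kashin}) there is
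$x\in\ker A$ with $\|x-z\|_1\le2\Lambda\delta\sqrt n$. Then
$$
\|x_{J^c}\|_1-\|x_J\|_1\le2\Lambda\delta\sqrt n,\qquad
\|x_J\|_1\ge\sqrt n/(4\Lambda).
$$
Replace $x_{J^c}$ by a vector supported in $J^c$ with the same image
under $A$ and minimal $\ell_1$ norm. By Carath\'eodory's theorem it can
be chosen $n$-sparse, and both inequalities persist. Let
$l=\lceil4\Lambda^2\delta n\rceil\le n$. If
$\|x_{J^c}\|_1>\|x_J\|_1$, the $l$ largest coordinates of $x_{J^c}$
carry an $\ell_1$ mass of at least
$(l/n)\sqrt n/(4\Lambda)\ge\Lambda\delta\sqrt n$, and we add them to
$J$. In either case $x\in\mathcal C_{m+l}$, so $\nu(A)<m+l$.

Thus $\nu(A)\in[m-1,m+l)$. The same holds for $G$, and hence for
$\Med\nu(G)$, which is also at least $n/(4\Lambda^2)-1$. The relative
error is at most $C\Lambda^4\delta\le n^{-c'}$ for $n\ge n_0(\eps)$.
\end{proof}

\noindent{\bf Remark:} For i.i.d.\ sub-gaussian entries, Lemma
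\ref{lem:onto} follows from \cite{RV}, Theorem 1.1. Both theorems of
this section therefore hold in that case too, with constants depending
on the entries. In particular they hold for random $\pm1$ matrices.

\section{Main technical result}\label{sec:tech}

In this section $n\le N\le e^\kappa$ and $Y$ has independent regular
columns $Y_i$, which we realize by independent processes
$(\Gamma_i,W_i)$. We write $Q_i,D_i$ for the associated matrices and
$Y_i(t)=\int_0^t\Gamma_i\,dW_i$. In addition to (\ref{eq:param}), set
$$
k=\sigma^3n,\qquad j=\sigma^7n,\qquad \tau=\kappa^{-2}.
$$
We derive Theorem \ref{thm:regular} from the following statement. It
concerns vectors with small coordinates, but it allows a shift and has a
much stronger probability bound.

\begin{thm}\label{thm:tech}
There is a deterministic set $V_0\subset2B_2^n$ with
$w(V_0)\le\sigma^3\sqrt n$ and the following property. Let
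$S\subset B_2^N$ be a finite nonempty set with $w(S)\le\kappa\sqrt n$
and $\|z\|_\infty\le k^{-1/2}$ for $z\in S$. Let $b\in\R^n$ satisfy
$|b|\le2\sqrt n$ and $h_{V_0}(b)\le\sigma\sqrt n$. Then
$$
\Bigl|\min_{z\in S}|b+Yz|-\E\min_{z\in S}|b+Gz|\Bigr|\le C\sqrt n/\kappa
$$
with probability at least $1-C\exp(-\sigma^2n/\kappa)$.
\end{thm}

\subsection{Proof of Theorem \ref{thm:regular}}

We first control sparse vectors. By It\^o's formula,
$$
|Y_i|^2-n=2\int_0^1\la Y_i(t),\Gamma_i(t)\,dW_i\ra
+\int_0^1\Tr D_i(t)\,dt .
$$
By (R1) and (R2), both terms have $L_p$ norm at most $C\kappa p\sqrt n$.
Taking $p=2\kappa$, we get
$\max_i\bigl||Y_i|^2-n\bigr|\le C\kappa^2\sqrt n$ with probability at
least $1-e^{-\kappa}$. The $k$-sparse vectors of $B_2^N$ form a set of
width at most $C\sqrt{k\kappa}$. Lemmas \ref{lem:alpt} i) and
\ref{lem:chevet} now show that, with probability at least
$1-Ce^{-\kappa}$, all $k$-sparse $x\in B_2^N$ satisfy
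\begin{equation}\label{eq:sparse}
\bigl||Yx|-\sqrt n|x|\bigr|\le\sqrt n|x|/\kappa,\qquad
h_{V_0}(Yx)\le C\kappa\sigma^{3/2}\sqrt n\le\sigma\sqrt n .
\end{equation}

For $z\in T$ let $I=\{i:|z_i|>k^{-1/2}\}$, so that $|I|\le k$. Let $x$
be a point within $1/\kappa$ of $z_I$, chosen from a fixed net of the
unit ball of $\R^I$ of cardinality at most $(3\kappa)^{|I|}$. This
divides $T$ into at most $\exp(Ck\kappa)$ classes indexed by the pairs
$(I,x)$. For each nonempty class let $S_{I,x}$ be the set of the
corresponding vectors $z_{I^c}$. Its width is at most $w(T)$. Put
$$
\mu_{I,x}(r)=\E\min_{z\in S_{I,x}}|re_1+Gz|,
$$
which is a $1$-Lipschitz function of $r$.

Condition on the columns indexed by $I$. If $b=Yx$ satisfies
(\ref{eq:sparse}), Theorem \ref{thm:tech} applies to $b$ and $S_{I,x}$,
and the expectation there equals $\mu_{I,x}(|b|)$ by rotation
invariance. Since $k\kappa=\kappa^{-4}\cdot\sigma^2n/\kappa$, we may
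take a union bound over all classes. Using (\ref{eq:sparse}) for $x$ and
for $z_I-x$, we obtain
$$
\Bigl|s_T(Y)-\min_{(I,x)}\mu_{I,x}(\sqrt n|x|)\Bigr|\le C\sqrt n/\kappa
$$
with probability at least $1-Ce^{-\kappa}$. The minimum depends only on
$T$, and the same estimate holds for $G$ in place of $Y$. By Gaussian
concentration, the minimum is within $C\sqrt n/\kappa$ of $\E s_T(G)$.
\qed

\subsection{Proof of Theorem \ref{thm:tech}}

We begin with the convex set of nearly Gaussian directions.

\begin{lemma}\label{lem:directions}
There is a symmetric compact convex set $V\subset\R^n$ with
$w(V)\le\sigma^3\sqrt n$ such that
$U=\{u\in B_2^n:h_V(u)\le1\}$ has the following property. For each
$t\in[0,1]$, with probability at least $1-e^{-2n}$, the matrices
$D_i=D_i(t)$ satisfy
\begin{equation}\label{eq:count}
\bigl|\{i:|\la D_iu,v\ra|>10\sigma^2\}\bigr|\le j
\qquad\text{for all } u\in U,\ v\in B_2^n .
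\end{equation}
\end{lemma}

\begin{proof}
Fix an even integer $p\in[\sigma^{-8},2\sigma^{-8}]$ and define the
seminorms
$$
\|u\|_{i,t}=\sup_{|v|\le1}\|\la D_i(t)u,v\ra\|_{L_p},\qquad
\|u\|_*=\sup_{i,t}\|u\|_{i,t}.
$$
Let $D'$ be an independent copy of $D=D_i(t)$. For $|v|\le1$,
$$
\E\la Du,v\ra^p=\la\E(Du)^{\otimes p},v^{\otimes p}\ra
\le\bigl|\E(Du)^{\otimes p}\bigr|=\bigl(\E\la Du,D'u\ra^p\bigr)^{1/2}.
$$
Hence $\E\|g\|_{i,t}^{2p}\le\E\la Dg,D'g\ra^p$. Given $D$ and $D'$, the
centered Gaussian chaos $\la Dg,D'g\ra-\Tr(DD')$ has $L_p$ norm at most
$Cp\|DD'\|_\HS\le Cp\kappa^2\sqrt n$. By (R2), applied conditionally on
$D'$, we also have $\|\Tr(DD')\|_{L_p}\le p\kappa^2\sqrt n$. Thus
$$
\E\|g\|_{i,t}^{2p}\le(Cp\kappa^2\sqrt n)^p .
$$
By (R3), restricting $t$ to a grid of mesh $n^{-6}$ changes $\|u\|_*$ by
at most $|u|/n$. There are then at most $e^p$ pairs $(i,t)$. Since
$n^{-1/4}=\sigma^{10}$, we get
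$$
\E\|g\|_*\le C\kappa\sqrt p\,n^{1/4}\le C\kappa\sigma^6\sqrt n
\le\sigma^5\sqrt n .
$$
We define $V$ by $h_V=\sigma^{-2}\|\cdot\|_*$.

For fixed $u\in U$ and $v\in B_2^n$, the events
$|\la D_iu,v\ra|>8\sigma^2$ are independent and have probability at most
$e^{-2p}$. The probability that more than $j$ of them occur is at most
$(Ne^{-2p})^j\le e^{-pj}\le e^{-n/\sigma}$. Take a union bound over
$(1/n)$-nets in $U$ and in $B_2^n$, each of cardinality at most
$(3n)^n$. The approximation changes $\la D_iu,v\ra$ by at most
$2\kappa/n\le2\sigma^2$, and (\ref{eq:count}) follows.
\end{proof}

The set $U$ is the intersection of $B_2^n$ with the polar of $V$.
Therefore
\begin{equation}\label{eq:dual}
h_U(y)=\min\{|y-v|+\rho:\ \rho\ge0,\ v\in\rho V\}.
\end{equation}
We set $V_0=V\cap2B_2^n$. For $y\ne0$, an optimal pair in
(\ref{eq:dual}) has $\rho\le|y|$ and $|v|\le2|y|$, so $v/|y|\in V_0$.
Since $|y-v|\ge|y|-\la v,y\ra/|y|$, we get
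\begin{equation}\label{eq:gap}
|y|-h_{V_0}(y)\le h_U(y)\le|y| .
\end{equation}

Fix $S$ and $b$ as in the theorem. For $\lambda\in[0,1]$ let
$h_\lambda=(1-\lambda)h_U+\lambda|\cdot|$. This is the support function
of $U_\lambda=(1-\lambda)U+\lambda B_2^n$. For an $n\times N$ matrix $M$
define
$$
F_\lambda(M)=\E_{\tilde g}\min_{z\in S}
\bigl(h_\lambda(b+Mz)+\tau\la\tilde g,z\ra\bigr).
$$
The auxiliary field $\tilde g$ will give estimates that do not depend on
$|S|$. We denote by $\nabla_i$ the gradient with respect to the $i$-th
column of $M$. The next lemma is deterministic.

\begin{lemma}\label{lem:hessian}
Let $0\le\lambda\le\kappa^{-5}$. There is a smooth function $\Phi$ with
bounded derivatives, $1$-Lipschitz in the Hilbert--Schmidt norm, such
that $|\Phi-F_\lambda|\le3\sigma\sqrt n$ and the following holds. For
every $M$ and all symmetric matrices $D_i$ with $\|D_i\|\le\kappa$, the
quantity
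$$
\Bigl|\sum_i\Tr\bigl(D_i\nabla_i^2\Phi(M)\bigr)\Bigr|
$$
is at most $n$. If the $D_i$ satisfy (\ref{eq:count}), it is at most
$C\sigma\sqrt n$.
\end{lemma}

\begin{proof}
Let $H(y)=\E h_\lambda(y+\sigma g)$. Then
$|H-h_\lambda|\le\sigma\sqrt n$ and $\nabla H\in U_\lambda$, and
integration by parts gives $\Tr\nabla^2H\le\sqrt n/\sigma$. Choose
$\beta>0$ with $\beta^{-1}\log|S|\le\sigma\sqrt n$ and put
$$
\mathcal E(z)=H(b+Mz+\sigma g)+\tau\la\tilde g,z\ra,\qquad
f=-\frac1\beta\log\sum_{z\in S}e^{-\beta\mathcal E(z)} .
$$
Let $\Phi(M)=\E f$; in this proof $\E$ refers to $g$ and $\tilde g$.
Clearly $|\Phi-F_\lambda|\le3\sigma\sqrt n$. Let $[\,\cdot\,]$ denote
the average over independent $z,z'\in S$ drawn with weights proportional
to $e^{-\beta\mathcal E}$. Write $u=\nabla H(b+Mz+\sigma g)$, and define
$u'$ from $z'$ in the same way. Then $\nabla_if=[z_iu]$, so $\Phi$ is
$1$-Lipschitz.

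Differentiating once more, we find
\begin{align*}
\nabla_i^2f&=[z_i^2\nabla^2H]-\beta\,[z_iu\otimes(z_iu-z_i'u')],\\
\sigma^{-1}\nabla_g[z_i^2u]
&=[z_i^2\nabla^2H]-\beta\,[z_i^2u\otimes(u-u')].
\end{align*}
The difference of the right sides is
$-\beta[z_i(z_i-z_i')u\otimes u']$. We pair with the symmetric matrix
$D_i$, symmetrize in $z,z'$ and integrate by parts in $g$. This gives
\begin{equation}\label{eq:identity}
\Tr(D_i\nabla_i^2\Phi)=\frac1\sigma\E\bigl[z_i^2\la D_iu,g\ra\bigr]
-\frac\beta2\E\bigl[(z_i-z_i')^2\la D_iu,u'\ra\bigr].
\end{equation}

We need two more integrations by parts. If $\phi(z)$ does not depend on
$\tilde g$, then
\begin{equation}\label{eq:ibp}
\frac\beta2\E\bigl[(z_i-z_i')(\phi(z)-\phi(z'))\bigr]
=-\frac1\tau\E\bigl[\tilde g_i\,\phi(z)\bigr].
\end{equation}
Also
$\E[\la g,u\ra]=\sigma\E[\Tr\nabla^2H]-\frac{\beta\sigma}2\E[|u-u'|^2]$.
Taking $\phi=z_i$ in (\ref{eq:ibp}) and summing over $i$, we obtain from
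these two identities
\begin{equation}\label{eq:fluct}
\frac\beta2\E[|z-z'|^2]\le\frac{w(S)}\tau\le\kappa^3\sqrt n,\qquad
\frac\beta2\E[|u-u'|^2]\le\frac{2\sqrt n}\sigma=2\kappa^6\sqrt n .
\end{equation}
Hence the sum over $i$ of (\ref{eq:identity}) is always at most
$(\kappa^7+\kappa^4)\sqrt n\le n$ in absolute value.

Now assume (\ref{eq:count}). Let $q=\max(|g|,h_V(g))$. Then $g/q\in U$
and $\E q\le2\sqrt n$. Since $z_i^2\le1/k$ and $j/k=\sigma^4$,
$$
\sum_iz_i^2|\la D_iu,g\ra|\le q\,(10\sigma^2+\kappa\sigma^4)
\le11\sigma^2q .
$$
So the first terms in (\ref{eq:identity}) contribute at most
$22\sigma\sqrt n$.

For the second terms, write $u=(1-\lambda)u_0+\lambda v$ and
$u'=(1-\lambda)u_0'+\lambda v'$ with $u_0,u_0'\in U$ and
$v,v'\in B_2^n$. Then
$$
\la D_iu,u'\ra=(1-\lambda)\la D_iu_0,u'\ra
+\lambda(1-\lambda)\la D_iu_0',v\ra+\lambda^2\la D_iv,v'\ra .
$$
Only the last term contains no vector of $U$, and it is quadratic in
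$\lambda$. Let $\delta=20\sigma^2+\lambda^2\kappa\le2\kappa^{-9}$ and
$$
\chi_i(u,u')=\bigl(|\la D_iu,u'\ra|-\delta\bigr)_+ .
$$
By (\ref{eq:count}), for any $u,u'\in U_\lambda$ at most $2j$ of the
numbers $\chi_i(u,u')$ are nonzero. They are bounded by $\kappa$ and are
$\kappa$-Lipschitz in each argument. We have
$|\la D_iu,u'\ra|\le\delta+\chi_i(u,u')$. By (\ref{eq:fluct}), the term
$\delta$ contributes at most $\delta\kappa^3\sqrt n\le2\sigma\sqrt n$.

For the term $\chi_i$ we write
\begin{equation}\label{eq:split}
(z_i-z_i')^2\chi_i(u,u')
=(z_i-z_i')\bigl(z_i\chi_i(u,u)-z_i'\chi_i(u',u')\bigr)+(z_i-z_i')r_i,
\end{equation}
where
$$
r_i=z_i\bigl(\chi_i(u,u')-\chi_i(u,u)\bigr)
-z_i'\bigl(\chi_i(u,u')-\chi_i(u',u')\bigr).
$$
By (\ref{eq:ibp}) with $\phi=z_i\chi_i(u,u)$, the first terms in
(\ref{eq:split}) contribute at most
$$
\tau^{-1}\cdot2j\,k^{-1/2}\kappa\cdot\E\|\tilde g\|_\infty
\le C\kappa^{7/2}\sigma^{11/2}\sqrt n\le\sigma\sqrt n .
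$$
At most $6j$ of the $r_i$ are nonzero, and
$|r_i|\le2k^{-1/2}\kappa|u-u'|$. Hence
$$
\sum_i|z_i-z_i'||r_i|\le5\kappa\sigma^2|z-z'|\,|u-u'| .
$$
By (\ref{eq:fluct}) and the Cauchy--Schwarz inequality, these terms
contribute at most $C\kappa^{11/2}\sigma^2\sqrt n\le\sigma\sqrt n$.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $0\le\lambda\le\kappa^{-5}$. With probability at least
$1-C\exp(-\sigma^2n/\kappa)$,
$$
|F_\lambda(Y)-\E F_\lambda(G)|\le C\sigma\sqrt n .
$$
\end{lemma}

\begin{proof}
Let $\xi(t)$ be a matrix, independent of all the processes, with
independent centered Gaussian columns of covariances
$\int_t^1\E Q_i(s)\,ds$. Put $Z(t)=Y(t)+\xi(t)$. Then $Z(0)$ has the law
of $G$, and $Z(1)=Y$. For a smooth $\Psi$ with bounded derivatives,
It\^o's formula applied to $(t,M)\mapsto\E\Psi(M+\xi(t))$ gives
\begin{equation}\label{eq:ito}
\frac d{dt}\E\Psi(Z(t))
=\frac12\,\E\sum_i\Tr\bigl(D_i(t)\nabla_i^2\Psi(Z(t))\bigr).
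\end{equation}

Let $\gamma=\sigma\sqrt n/\kappa$ and $\omega=\sigma^2n/\kappa$. The
function $\ell(x)=e^{\gamma x}/(1+e^{\gamma x})$ satisfies
$|\ell'|\le\gamma\ell$ and $|\ell''|\le\gamma^2\ell$. With $\Phi$ from
Lemma \ref{lem:hessian}, a constant $C_1$ to be chosen and either sign,
take
$$
\Psi=\ell\bigl(\pm(\Phi-\E\Phi(G))-C_1\sigma\sqrt n\bigr).
$$
The sum in (\ref{eq:ito}) equals
$$
\pm\ell'\sum_i\Tr(D_i\nabla_i^2\Phi)
+\ell''\sum_i\la D_i\nabla_i\Phi,\nabla_i\Phi\ra .
$$
It is always at most $n^2$. When (\ref{eq:count}) holds it is at most
$(C\gamma\sigma\sqrt n+\gamma^2\kappa)\Psi=C_0\omega\Psi$, where $C_0$
does not depend on $C_1$. By Lemma \ref{lem:directions}, the function
$\varphi(t)=\E\Psi(Z(t))$ satisfies
$$
\varphi'\le C_0\omega\varphi+n^2e^{-2n}.
$$
Gaussian concentration gives
$\varphi(0)\le\exp(\gamma^2/2-C_1\omega)\le e^{(1-C_1)\omega}$. With
$C_1=C_0+2$, Gronwall's lemma yields $\varphi(1)\le2e^{-\omega}$. Since
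$\ell\ge1/2$ on $[0,\infty)$, the lemma follows.
\end{proof}

For the Gaussian matrix, the parameter $\lambda$ has almost no effect.

\begin{lemma}\label{lem:gauss}
One has $\E F_0(G)\ge\E F_1(G)-C\sigma\sqrt n$.
\end{lemma}

\begin{proof}
We condition on $\tilde g$ and set
$f(y)=\min_{z\in S}(|y+Gz|+\tau\la\tilde g,z\ra)$. This is $1$-Lipschitz
in $y$ and in $G$. By rotation invariance, $\E f(y)=\mu(|y|)$ for a
$1$-Lipschitz function $\mu$.

We claim that
\begin{equation}\label{eq:mono}
\mu(\alpha r)\le\mu(r)+1\qquad\text{for } r\ge0,\ 0\le\alpha\le1 .
\end{equation}
Replace the first row $g_1$ of $G$ by $\alpha g_1+\sqrt{1-\alpha^2}g_1'$,
where $g_1'$ is an independent copy, and call the new matrix $G'$. It
has the law of $G$. If $z$ attains the minimum in $f(re_1)$, then
$$
|\alpha re_1+G'z|\le|re_1+Gz|+|\la g_1',z\ra| .
$$
As $z$ is independent of $g_1'$, this proves (\ref{eq:mono}).

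Let $\rho_*=\max_S|b+Gz|$. By Lemma \ref{lem:chevet} there is
$\rho_0=C\kappa\sqrt n$ such that
$\E\rho_*\mathbf 1_{\{\rho_*>\rho_0\}}\le1$. Put
$$
\Xi=\sup_{v\in\rho_0V}\bigl|f(b-v)-\mu(|b-v|)\bigr| .
$$
By Sudakov's inequality, $\rho_0V$ has a $\sigma\sqrt n$-net of
cardinality at most $\exp(C\kappa^2\sigma^4n)\le\exp(\sigma^2n)$.
Gaussian concentration gives $\E\,\Xi\le C\sigma\sqrt n$.

If $v\in\rho V$, then $|b-v|+\rho\ge h_U(b)\ge|b|-\sigma\sqrt n$, by
(\ref{eq:dual}) and (\ref{eq:gap}). So (\ref{eq:mono}) and the Lipschitz
property give
$$
\mu(|b-v|)+\rho\ge\mu(|b-v|+\rho)\ge\mu(h_U(b))-1
\ge\mu(|b|)-\sigma\sqrt n-1 .
$$
If $\rho_*\le\rho_0$, the optimal $\rho$ in (\ref{eq:dual}) for
$y=b+Gz$ is at most $\rho_0$ for every $z\in S$. Otherwise we use
$h_U(y)\ge0\ge|y|-\rho_*$. In both cases
$$
\min_{z\in S}\bigl(h_U(b+Gz)+\tau\la\tilde g,z\ra\bigr)
\ge\mu(|b|)-\sigma\sqrt n-1-\Xi-\rho_*\mathbf 1_{\{\rho_*>\rho_0\}} .
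$$
It remains to take the expectation in $G$ and then in $\tilde g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tech}]
For each $M$, the function $\lambda\mapsto F_\lambda(M)$ is
nondecreasing. It is also concave, being an average of minima of affine
functions. Let $\lambda=\kappa^{-5}$. By monotonicity and Lemma
\ref{lem:gauss}, both $\E F_0(G)$ and $\E F_\lambda(G)$ are within
$C\sigma\sqrt n$ of $\E F_1(G)$. By Lemma \ref{lem:compare}, the same is
true of $F_0(Y)$ and $F_\lambda(Y)$, with the required probability.
Concavity then gives
$$
0\le F_1(Y)-F_0(Y)\le\frac{F_\lambda(Y)-F_0(Y)}\lambda
\le\frac{C\sigma\sqrt n}\lambda=\frac{C\sqrt n}\kappa .
$$
Thus $|F_1(Y)-\E F_1(G)|\le C\sqrt n/\kappa$. Finally, for every $M$,
$$
\Bigl|F_1(M)-\min_{z\in S}|b+Mz|\Bigr|\le\tau w(S)\le\sqrt n/\kappa ,
$$
which completes the proof.
\end{proof}

\subsection{Limits of the comparison}

{\bf 1)} The infimum cannot be replaced by a supremum. Let $N=n^2$ and
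let $T$ be the set of $n$-sparse unit vectors. For symmetric exponential
entries, $\E\sup_T|Az|\ge c\sqrt n\log n$ by \cite{ALPT}, Proposition
5.5, whereas $\E\sup_T|Gz|\le C\sqrt{n\log n}$. In our proof, a supremum
would be convex in $\lambda$, and the last step would fail.

\medskip\noindent
{\bf 2)} The hypotheses that give the RIP in \cite{ALPT}, namely
sub-exponential marginals and concentration of the norm, do not give
universality. Let $n$ be even and $N=2n$. For each column choose the
first or the second half of the coordinates at random, put independent
signs $\pm\sqrt2$ there, and put zeros elsewhere. The columns are
isotropic, sub-gaussian and of norm $\sqrt n$. If $T$ is the set of
$(n/2+1)$-sparse unit vectors, then $s_T(A)=0$. On the other hand
$s_T(G)\ge c\sqrt n$ with high probability, because
$\PP(|Gz|\le t\sqrt n)\le(Ct)^n$ and $T$ has a $t$-net of cardinality
$2^N(3/t)^{n/2+1}$.

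\medskip\noindent
{\bf 3)} Some bound on $N$ is necessary. If $N=\lceil e^n\rceil$ and
$T=\{e_1,\dots,e_N\}$, then $s_T(A)=\sqrt n$ for random signs, while
$s_T(G)\le\sqrt n/2$ with high probability. We do not know whether
Theorem \ref{thm:main} holds with an error $o(\sqrt n)$ for all
$N=e^{o(n)}$.

\end{document}
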